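# Spin glasses with conservative dynamics: equilibrium fluctuations and Green–Kubo formula at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Kawasaki dynamics of a finite range Ising spin glass on $\mathbb Z^d$ with bounded symmetric couplings, for instance the $\pm J$ Edwards–Anderson model, in equilibrium at zero magnetization. We prove, in every dimension and at every positive temperature, that the diffusively rescaled fluctuation field converges to the sum of two independent Gaussian fields. The first is a white noise frozen in time, whose variance is the Edwards–Anderson parameter $q$. The second is an Ornstein–Uhlenbeck process with variance $1-q$ and diffusion matrix $\kappa/(1-q)$, where $\kappa$ is the Green–Kubo conductivity. The convergence of the second component also holds, in probability, conditionally on the disorder and on the pure state. No mixing condition, spectral gap or uniqueness of the Gibbs measure is assumed.

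*Key words:* Spin glasses, nongradient systems, equilibrium fluctuations, gauge invariance.

*Mathematics Subject Classification:* 60K35, 82C22, 82C44.

## 1 Introduction

The long wavelength fluctuations of a conserved quantity in equilibrium are expected to follow a linear stochastic heat equation. Its diffusion matrix should be the Green–Kubo conductivity divided by the static susceptibility, see [K], [Sp]. To prove this one has to replace the microscopic current by a multiple of the gradient of the conserved field. This is the Boltzmann–Gibbs principle of Brox and Rost [BR].

For nongradient systems the replacement rests on the method of Varadhan [V]. Equilibrium fluctuations were derived in this way for product measures by Lu [Lu], Chang [C] and Funaki [Fu]; see [GMN], [GZ] for recent quantitative and second order results. Varadhan and Yau [VY] extended the method to Gibbs measures satisfying strong mixing conditions. Its central step is a characterization of closed forms, which uses a spectral gap of order $\ell^{-2}$ in boxes of side $\ell$, see also [BS].

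Less is known when the Hamiltonian is random. Faggionato and Martinelli [FM], for $d\ge3$, and Quastel [Q], in all dimensions, obtained the hydrodynamic limit in a bounded random field, where the Gibbs measures are still product measures. For random couplings, Cancrini and Martinelli [CM] proved the diffusive scaling of the gap for the dilute ferromagnet below the percolation threshold. For the spin glass of Edwards and Anderson [EA] we know of no fluctuation theorem at any finite temperature. At low temperature the usual method does not apply: no mixing estimate is available, and even the structure of the set of pure states is debated, see [NRS].

In this paper we determine the equilibrium fluctuations of spin glasses at all temperatures. Only the fraction $1-q$ of the static variance relaxes. The susceptibility in the Einstein relation is therefore $1-q$, the expression proposed by Fischer [Fi], although the total static variance equals $1$. The diffusion matrix is bounded above and below, locally uniformly in the temperature. Thus the magnetization has no critical slowing down at a spin glass transition. The proof does not need to decide whether $q>0$.

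We use gauge invariance in place of mixing. This symmetry is classical in the statics of spin glasses, see [N]. The Kawasaki dynamics does not have it, but spin flips do. We decompose every function according to the characters of the gauge group, which are indexed by finite sets $B\subset\mathbb Z^d$. An exchange across a bond $b$ then couples only $B$ and $B\triangle b$. Our main estimate, Lemma 3.5, bounds a nonconservative Dirichlet form by the conservative one, on the sets $B$ that can be reached from a single point in $n$ such steps. It allows us to localize a function by a multiplier in the variable $B$, and this replaces the characterization of closed forms.

Three further ideas are borrowed. The correctors are those of [V], allowed to depend on the disorder as in [FM], [Q]. The use of weak limits tested against divergence free fields comes from two-scale convergence, see [ZP]. The moving particle lemma, and the lower bound on the conductivity that it implies, come from [Q] and [SY].

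We work in infinite volume, at zero magnetization and with bounded couplings. Gaussian couplings and the nonlinear hydrodynamic equation are not treated.

## 2 The model and the main results

### 2.1. The model

Fix integers $d,r\ge1$ and an inverse temperature $\beta\in[0,\infty)$. We write $|\cdot|$ for the $\ell^1$ norm and $e_1,\dots,e_d$ for the canonical basis. Let $\mathcal I$ be the family of nonempty subsets of $\mathbb Z^d$ of diameter at most $r$. A configuration consists of couplings and spins,
$$\omega=(J,\sigma)\in\Omega=[-1,1]^{\mathcal I}\times\{-1,1\}^{\mathbb Z^d},$$
and the formal Hamiltonian is
$$H(\omega)=-\sum_{A\in\mathcal I}J_A\sigma_A,\qquad \sigma_A=\prod_{x\in A}\sigma_x .$$
A function is *local* if it is continuous and depends on finitely many coordinates. The shift $\tau_x$ acts on both $J$ and $\sigma$, with $\tau_x\sigma_0=\sigma_x$. The flip $\theta_x$ changes the sign of $\sigma_x$ and leaves $J$ fixed. We let both act on functions by composition.

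A *gauge transformation* $g\in\{-1,1\}^{\mathbb Z^d}$ acts by
$$g\omega=\big((g_AJ_A)_A,(g_x\sigma_x)_x\big),\qquad g_A=\prod_{x\in A}g_x .$$
A function is called *even* or *odd* according to its parity under $g\equiv-1$.

**Definition.** *An equilibrium state is a probability measure $Q$ on $\Omega$, with expectation $E$, such that:*

* (Q1) *$E[\theta_xf]=E\big[f\exp\{-2\beta\sum_{A\ni x}J_A\sigma_A\}\big]$ for all $x$ and all bounded $f$;*
* (Q2) *$Q$ is gauge invariant;*
* (Q3) *$Q$ is translation invariant and ergodic.*

Condition (Q1) says that, given $J$, the spins have a Gibbs distribution. Suppose that the $J_A$ are independent and symmetric, with a translation invariant law. Then the limits of the joint law of $(J,\sigma)$ with periodic boundary conditions are mixtures of equilibrium states, for every $\beta$; see Lemma 5.1. The Edwards–Anderson model is the case where only nearest neighbour couplings are present. Symmetric random fields and many-spin couplings are allowed as well.

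We fix an equilibrium state, and denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and the norm of $L^2(Q)$.

Let $\mathcal F$ be the $\sigma$-field of the events invariant under all flips. It is the intersection of the $\sigma$-fields $\mathcal F_n$ generated by $J$ and $\{\sigma_z:|z|\ge n\}$. Conditioning on $\mathcal F$ fixes the couplings and the pure state, see [G, Chapter 7]. Set
$$m_x=E[\sigma_x\mid\mathcal F],\qquad \hat\sigma_x=\sigma_x-m_x,\qquad q=E[m_0^2],\qquad \chi=E[\hat\sigma_0^2]=1-q. \tag{2.1}$$
The number $q$ is the Edwards–Anderson parameter.

Let $\omega^{xy}$ be obtained from $\omega$ by exchanging $\sigma_x$ and $\sigma_y$, and let $\nabla_{xy}f(\omega)=f(\omega^{xy})-f(\omega)$. For a bond $b=\{x,x+e_i\}$ we write $\nabla_b$ or $\nabla_{x,i}$, and we put $\nabla_i=\nabla_{0,i}$. The Kawasaki dynamics has generator
$$Lf=\sum_bc_b\nabla_bf,\qquad c_{\{x,x+e_i\}}=\tau_xc_i .$$
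The rates $c_i$ are local and even, and satisfy
$$c_*^{-1}\le c_i\le c_*,\qquad c_b(\omega^b)=c_b(\omega)\,e^{\beta\nabla_bH(\omega)} .$$
The Metropolis and heat bath rates are examples. Unless stated otherwise, constants $C$ depend only on $d$, $r$, $c_*$ and an upper bound for $\beta$.

The closure of $L$ generates a Feller process on $\Omega$, along which $J$ is constant, and local functions form a core [Li, Chapter I]. Every measure satisfying (Q1) is reversible. The Dirichlet form of $Q$ is
$$\mathcal E(u)=\langle u,-Lu\rangle=\tfrac12\sum_bE\big[c_b(\nabla_bu)^2\big].$$
If $A\in\mathcal F$, the measure $\mathbf 1_AQ$ satisfies (Q1) and is therefore invariant. Hence, at any given time, an $\mathcal F$-measurable function almost surely has its initial value. This applies in particular to $m_x$.

### 2.2. The macroscopic equation

For a local $f$ let $\Gamma_f=\sum_x\tau_xf$. The sum is formal, but $\nabla_i\Gamma_f$ is a local function. Put $\vartheta_i=\sigma_0-\sigma_{e_i}$. The conductivity $\kappa$ is the symmetric matrix given by the Green–Kubo formula in its variational form, see [Sp]:
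$$a\cdot\kappa a=\frac12\inf_{f\ \rm local}\sum_{i=1}^dE\Big[c_i\big(a_i\vartheta_i+\nabla_i\Gamma_f\big)^2\Big],\qquad a\in\mathbb R^d. \tag{2.2}$$
By (Q1), the variance of $\sigma_0$ given $J$ and all other spins is bounded below, so $C^{-1}\le\chi\le1$. We define
$$D=\frac{\kappa}{1-q},\qquad \mathcal A=\nabla\cdot D\nabla .$$

Let $\mathcal S$ be the Schwartz space of $\mathbb R^d$. The limit process $Z$ is the continuous $\mathcal S'$-valued solution of
$$Z_t(G)=Z_0(G)+\int_0^tZ_s(\mathcal AG)\,ds+R_t(G),\qquad G\in\mathcal S. \tag{2.3}$$
Here $Z_0$ is a white noise of variance $\chi$, and $R$ is an independent centered Gaussian process with
$$\mathbf E[R_t(G)R_s(G')]=2(t\wedge s)\int\nabla G\cdot\kappa\nabla G'. \tag{2.4}$$
Equation (2.3) determines $Z$ from $(Z_0,R)$ by variation of constants. The solution is the stationary Ornstein–Uhlenbeck process with $\mathbf E[Z_t(G)Z_0(G')]=\chi\int G'e^{t\mathcal A}G$, see [HS].

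### 2.3. The main results

Let $(\omega_t)$ be the process with generator $N^2L$ and initial law $Q$, and let $\mathbf E$ be its expectation. For $F\in\mathcal S$ and $f\in L^2(Q)$ put
$$X_N(F,f)=N^{-d/2}\sum_xF(x/N)\,\tau_xf .$$
The fluctuation field, its frozen part and its thermal part are
$$Y^N(G)=X_N(G,\sigma_0),\qquad W^N(G)=X_N(G,m_0),\qquad Z^N(G)=X_N(G,\hat\sigma_0).$$
Along the process, $Y^N_t$ is $Y^N$ evaluated at $\omega_t$, the field $W^N$ is evaluated at $\omega_0$, and $Z^N_t=Y^N_t-W^N$. For each $t$, almost surely, $Z^N_t$ is the value of $Z^N$ at $\omega_t$. Fix $T>0$.

**Theorem 2.1.** *Let $d\ge1$ and $\beta\ge0$, and let $Q$ be any equilibrium state. Then*
$$C^{-1}\,\mathrm{Id}\le D\le C\,\mathrm{Id}, \tag{2.5}$$
*and $(W^N,Z^N)$ converges in law in $\mathcal S'\times D([0,T],\mathcal S')$ to $(W,Z)$. Here $Z$ is the process (2.3), and $W$ is a white noise of variance $q$ independent of $Z$.*

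**Theorem 2.2.** *Under the same assumptions, let $G_1,\dots,G_k\in\mathcal S$ and let $\Psi$ be bounded and continuous on $D([0,T],\mathbb R^k)$. Then*
$$\mathbf E\big[\Psi\big(Z^N(G_1),\dots,Z^N(G_k)\big)\,\big|\,\mathcal F\big]\longrightarrow \mathbf E\big[\Psi\big(Z(G_1),\dots,Z(G_k)\big)\big]$$
*in $Q$-probability, where the conditioning refers to the initial configuration.*

By (Q2), the spins are independent symmetric signs under $Q$. The fourth moments of $Y^N(G)$ are thus bounded, and Theorem 2.1 gives the scaling limit of the space-time correlations.

**Corollary 2.3.** *For $G,G'\in\mathcal S$ and $t\ge0$,*
$$\lim_{N\to\infty}\mathbf E\big[Y^N_t(G)Y^N_0(G')\big]=q\int GG'+(1-q)\int G'\,e^{t\mathcal A}G .$$

## 3 Strategy of proof and basic estimates

### 3.1. The steps to prove Theorems 2.1 and 2.2

We obtain both theorems at once by following two replicas in the same pure state. Let $Q^{(2)}$ be the law on pairs $(\omega,\omega')$ defined by
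$$Q^{(2)}(f\otimes f')=E\big[E[f\mid\mathcal F]\,E[f'\mid\mathcal F]\big].$$
Under $Q^{(2)}$, an $\mathcal F$-measurable function takes the same value on the two replicas. The first step is static.

**Proposition 3.1.** *Under $Q^{(2)}$, the fields $W^N(\omega)$, $Z^N(\omega)$, $Z^N(\omega')$ converge, in the sense of finite dimensional distributions, to independent white noises of variances $q$, $\chi$, $\chi$.*

The second step is an asymptotic integration by parts. Set
$$\|u\|_N^2=\|u\|^2+N^2\mathcal E(u),\qquad \mathcal U_N=\{u\text{ local}:\ \|u\|_N\le1\}.$$
We call $\varphi=(\varphi_1,\dots,\varphi_d)\in L^2(Q)^d$ a *divergence free flux* if each $\varphi_i$ is odd and vanishes on $\{\sigma_0=\sigma_{e_i}\}$, and
$$\sum_i\langle\varphi_i,\nabla_i\Gamma_f\rangle=0\qquad\text{for all local }f. \tag{3.1}$$
No locality is required of $\varphi$.

**Proposition 3.2.** *Let $\varphi$ be a divergence free flux and $F\in\mathcal S$. Then, uniformly in $u\in\mathcal U_N$,*
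$$N^{1-d/2}\sum_{x,i}F(x/N)\langle\tau_x\varphi_i,\nabla_{x,i}u\rangle=-\frac1\chi\sum_i\langle\varphi_i,\vartheta_i\rangle\,\langle u,Z^N(\partial_iF)\rangle+o(1). \tag{3.2}$$

The third step is the Boltzmann–Gibbs principle. Equip $L^2(Q)^d$ with the scalar product $(\xi,\xi')_c=\frac12\sum_iE[c_i\xi_i\xi_i']$. Let $\xi^j$ be the projection of $(\mathbf 1_{i=j}\vartheta_i)_i$ on the orthogonal complement of $\{(\nabla_i\Gamma_f)_i:f\text{ local}\}$. The transformation $g\equiv-1$ is an isometry which preserves this subspace, so $\xi^j$ is odd. Consequently $\varphi^j=(c_i\xi^j_i)_i$ is a divergence free flux, and by (2.2)
$$\kappa_{ij}=(\xi^i,\xi^j)_c=\tfrac12\langle\varphi^j_i,\vartheta_i\rangle. \tag{3.3}$$

Given $\varepsilon>0$, choose odd local functions $f_1,\dots,f_d$ such that
$$\xi^{j,\varepsilon}=\big(\mathbf 1_{i=j}\vartheta_i+\nabla_i\Gamma_{f_j}\big)_i$$
is within distance $\varepsilon$ of $\xi^j$. The matrix $\kappa^\varepsilon_{ij}=(\xi^{i,\varepsilon},\xi^{j,\varepsilon})_c$ tends to $\kappa$ as $\varepsilon\to0$. For $G\in\mathcal S$ define
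$$w_N=\frac1N\sum_jX_N(\partial_jG,f_j),\qquad v_N=Y^N(G)+w_N,\qquad V_N=N^2Lv_N-Z^N(\mathcal AG).$$
The series for $v_N$ and $Lv_N$ converge uniformly, so $v_N$ is in the domain of $L$. By Taylor's formula, uniformly in $\omega$,
$$N^{1+d/2}\,\nabla_{x,i}v_N=\sum_j\partial_jG(x/N)\,\tau_x\xi_i^{j,\varepsilon}+O\big(N^{-1}(1+|x|/N)^{-d}\big), \tag{3.4}$$
with a constant that depends on $G$ and on the $f_j$.

**Proposition 3.3.** *There is a constant $C_{G,T}$, independent of $\varepsilon$, such that*
$$\limsup_{N\to\infty}\mathbf E\Big[\sup_{t\le T}\Big(\int_0^tV_N(\omega_s)\,ds\Big)^2\Big]\le C_{G,T}\,\varepsilon^2 .$$
*Moreover, $\sup_{t\le T}|w_N(\omega_t)|\to0$ in probability.*

The three propositions are proved in Subsections 3.3–3.5.

### 3.2. Basic estimates

For a finite set $B\subset\mathbb Z^d$, let $\mathcal H_B$ be the space of $u\in L^2(Q)$ such that $u(g\,\cdot)=g_Bu$ for every $g$. By (Q2) these spaces are orthogonal. They span $L^2(Q)$, since a local function has the finite Fourier expansion
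$$u=\sum_Bu_B,\qquad u_B(\omega)=\int g_B\,u(g\omega)\,dg,$$
where $dg$ is the uniform product measure. The $u_B$ are then local too. For any $u\in L^2(Q)$ we denote by $u_B$ its projection on $\mathcal H_B$. A set is called *odd* if its cardinality is odd. Odd functions have components only on odd sets.

We have $\tau_x\mathcal H_B=\mathcal H_{B+x}$ and $\sigma_A\mathcal H_B=\mathcal H_{A\triangle B}$. By (Q1), the flips $\theta_x$ are operators on $L^2(Q)$ of norm at most $C$. They commute with gauge transformations, so they and their adjoints preserve each $\mathcal H_B$. Gauge transformations preserve $\mathcal F$, so $m_x$ and $\hat\sigma_x$ belong to $\mathcal H_{\{x\}}$. We also note that a function which is almost surely invariant under every flip has an $\mathcal F$-measurable version, because flips generate a countable group and preserve null sets.

For $x\ne y$ let $\delta_{xy}=\theta_x\theta_y-1$. We use the abbreviations $\delta_b,\delta_{x,i},\delta_i$ as for $\nabla$. Since $\nabla_{xy}=\frac12(1-\sigma_x\sigma_y)\delta_{xy}$, we obtain the basic identity
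$$2(\nabla_{xy}u)_B=\delta_{xy}u_B-\sigma_x\sigma_y\,\delta_{xy}u_{B\triangle\{x,y\}} . \tag{3.5}$$

The first estimate is known, see [SY], [Q]. A proof in our setting is given in the Appendix.

**Lemma 3.4 (Moving particle lemma).** *For local $u$ and $y\neq0$,*
$$\sum_x\|\nabla_{x,x+y}u\|^2\le C|y|^2\,\mathcal E(u).$$

For a finite set of bonds $\gamma$, let $\partial\gamma$ be the set of sites that belong to an odd number of bonds of $\gamma$. For odd $B$ define
$$\rho(B)=\min\{\#\gamma:\ \partial\gamma=B\triangle\{0\}\}.$$
Adding a bond to $\gamma$, or translating $\gamma$ and adding a path, shows that
$$|\rho(B\triangle b)-\rho(B)|\le1,\qquad \rho(B+x)\le\rho(B)+|x|. \tag{3.6}$$

**Lemma 3.5.** *For local $u$ and every integer $n\ge1$,*
$$\sum_{B\ {\rm odd}:\ \rho(B)\le n}\ \sum_b\|\delta_bu_B\|^2\le C\big(\|u\|^2+n^2\mathcal E(u)\big).$$

**Proof.** We write the flip of a bond as a product of two long range double flips through an auxiliary site $y$. The site is chosen so that it can almost be recovered from the resulting set.

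For each odd $B$ with $\rho(B)\le n$, fix $\gamma_B$ with $\#\gamma_B\le n$ and $\partial\gamma_B=B\triangle\{0\}$. Let $\Lambda(y,k)=\{z:|z-y|\le k\}$. Call $y$ *clear for $B$* if, for every integer $k\ge1$, the ball $\Lambda(y,k)$ contains fewer than $k/3$ bonds of $\gamma_B$.

*Step 1: at most $(15n)^d$ sites are not clear.* Each such site is the center of a ball of some radius $k\le3n$ that contains at least $k/3$ bonds of $\gamma_B$. There are finitely many of these balls. Selecting them greedily by decreasing radius, we get disjoint balls $\Lambda(y_j,k_j)$ such that the balls $\Lambda(y_j,2k_j)$ cover all the centers. Disjointness gives $\sum_jk_j\le3n$. The number of centers is thus at most $\sum_j(5k_j)^d\le(15n)^d$.

*Step 2: averaging.* Let $K=31d$. Call the ordered pair $(x,y)$ *admissible for $B$* if $\rho(B)\le n$, the site $y$ is clear for $B$, and $6n<|x-y|\le Kn$.

Let $b=\{x,x'\}$ be a bond. The ball $\Lambda(x,Kn-1)$ has at least $(31n)^d$ sites, and $\Lambda(x,6n+1)$ has at most $(15n)^d$. By Step 1, there are at least $n^d$ sites $y$ such that both $(x,y)$ and $(x',y)$ are admissible for $B$. For these sites we use
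$$\delta_b=\theta_{x'}\theta_y\,\delta_{xy}+\delta_{x'y}.$$
Averaging over $y$ and summing over $b$, we find
$$\sum_b\|\delta_bu_B\|^2\le Cn^{-d}\sum_{(x,y)\ {\rm admissible\ for}\ B}\|\delta_{xy}u_B\|^2 .$$
By (3.5),
$$\|\delta_{xy}u_B\|^2\le8\|(\nabla_{xy}u)_B\|^2+C\|u_{B\triangle\{x,y\}}\|^2 .$$
Now sum over $B$. By orthogonality and Lemma 3.4, the first term contributes at most $Cn^2\mathcal E(u)$. The second contributes at most $Cn^{-d}\sum_{B'}\#P(B')\,\|u_{B'}\|^2$, where
$$P(B')=\{(x,y):\ (x,y)\text{ is admissible for }B'\triangle\{x,y\}\}.$$
It remains to show that $\#P(B')\le2(4n+1)^d$.

*Step 3: counting.* Take $(x,y)$ and $(\tilde x,\tilde y)$ in $P(B')$. Put $B=B'\triangle\{x,y\}$ and $\tilde B=B'\triangle\{\tilde x,\tilde y\}$. The set $\gamma=\gamma_B\triangle\gamma_{\tilde B}$ has at most $2n$ bonds, and
$$\partial\gamma=\{x,y\}\triangle\{\tilde x,\tilde y\}.$$
Each connected component of the graph $(\mathbb Z^d,\gamma)$ therefore has diameter at most $2n$. It also contains an even number of the four points $x,y,\tilde x,\tilde y$, counted with multiplicity. The points $x$ and $y$ lie in different components, and so do $\tilde x$ and $\tilde y$. Only two cases are possible:

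* the pairs are *parallel*: $x$ is connected to $\tilde x$, and $y$ to $\tilde y$;
* the pairs are *crossed*: $x$ is connected to $\tilde y$, and $y$ to $\tilde x$.

In the parallel case we have $y=\tilde y$. Indeed, suppose that $k=|y-\tilde y|\ge1$, and take a self-avoiding path in $\gamma$ from $y$ to $\tilde y$. Its first $k$ bonds lie in $\Lambda(y,k)\subset\Lambda(\tilde y,2k)$. By clearness, fewer than $k/3$ of them belong to $\gamma_B$, and fewer than $2k/3$ belong to $\gamma_{\tilde B}$. This is impossible.

Hence at most $(4n+1)^d$ pairs are parallel to a given pair. Now fix $(x_0,y_0)\in P(B')$, and let $(x,y)$ and $(\tilde x,\tilde y)$ both be crossed with it. Then $|y-\tilde y|\le4n$. If these two pairs were crossed with each other, we would have $|y-\tilde x|\le2n$ and so $|\tilde x-\tilde y|\le6n$, contrary to admissibility. They are therefore parallel. It follows that at most $(4n+1)^d$ pairs are crossed with $(x_0,y_0)$. $\square$

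The next lemma says that, apart from frozen quantities, the magnetization is the only odd quantity conserved by exchanges.

**Lemma 3.6.** *Let $B_0$ be odd, let $f\in\mathcal H_{B_0}$ satisfy $E[f\mid\mathcal F]=0$, and let $F\in C_c^\infty(\mathbb R^d)$. Put $\alpha(f)=\chi^{-1}\sum_z\langle f,\sigma_z\rangle$, a sum with at most one nonzero term. For any sequence $u_N\in\mathcal U_N$,*
$$\langle u_N,X_N(F,f)\rangle-\alpha(f)\,\langle u_N,Z^N(F)\rangle\longrightarrow0 .$$

**Proof.** Let $U^N=N^{-d/2}\sum_zF(z/N)\tau_{-z}u_N$. Then $\langle u_N,X_N(F,h)\rangle=\langle U^N_B,h\rangle$ for $h\in\mathcal H_B$. The Schwarz inequality and Lemma 3.4 give
$$\|U^N_B\|^2\le C_F\sum_z\|(u_N)_{B+z}\|^2,\qquad \|\nabla_{xy}U^N\|^2\le C_F|x-y|^2N^{-2}.$$
From any subsequence we may thus extract a further one along which $U^N_B$ converges weakly to some $U_B$, for every odd $B$. It suffices to prove the claim along such a subsequence. The limits have three properties:

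1. $\sum_B\|U_B\|^2\le C_F$, when the sum runs over odd sets no two of which are translates of each other.
2. $\delta_{xy}U_B=\sigma_x\sigma_y\,\delta_{xy}U_{B\triangle\{x,y\}}$ for $x\neq y$, by (3.5).
3. $U_{\{y\}}=\tau_yU_{\{0\}}$, since the smoothness of $F$ gives $\|U^N_{\{y\}}-\tau_yU^N_{\{0\}}\|=O(1/N)$.

Fix an odd $B$ and a site $x$ with $B\ne\{x\}$. As $B\triangle\{x\}$ is not empty, we can choose $y_k\to\infty$ so that the sets $B\triangle\{x,y_k\}$ have distinct diameters. By property 1, $\|U_{B\triangle\{x,y_k\}}\|\to0$. By property 2, $\theta_x\theta_{y_k}U_B\to U_B$.

On the other hand, $\theta_yU\to U$ as $y\to\infty$ for every $U\in L^2(Q)$, because this holds for local functions and the flips are uniformly bounded. We conclude that
$$\theta_xU_B=U_B\qquad\text{whenever }B\ne\{x\}.$$

Thus $U_B$ is $\mathcal F$-measurable if $\#B\ge3$. Moreover $U_{\{0\}}=a\sigma_0+a'$, where
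$$a=\tfrac12\sigma_0(1-\theta_0)U_{\{0\}},\qquad a'=\tfrac12(1+\theta_0)U_{\{0\}}$$
are invariant under all flips. Apply property 2 with $B=\{0\}$ and $x=0$, and use property 3. This gives $a=\tau_ya$ for every $y$, so $a$ is constant by (Q3).

It follows that $\langle u_N,Z^N(F)\rangle\to\langle U_{\{0\}},\hat\sigma_0\rangle=a\chi$. Since $E[f\mid\mathcal F]=0$, we also get
$$\langle u_N,X_N(F,f)\rangle\to\langle U_{B_0},f\rangle=a\sum_z\langle f,\sigma_z\rangle=a\chi\,\alpha(f).\qquad\square$$

### 3.3. Proof of Proposition 3.1

Primes refer to the second replica. For $G_1,G_2,G_3\in\mathcal S$ put
$$a_x=N^{-d/2}\big(G_1(x/N)\,m_x+G_2(x/N)\,\hat\sigma_x+G_3(x/N)\,\hat\sigma'_x\big).$$
The measure $Q^{(2)}$ is invariant when the same $g$ is applied to both replicas, and this maps $a_x$ to $g_xa_x$. Averaging over $g$,
$$Q^{(2)}\Big(e^{i\sum_xa_x}\Big)=Q^{(2)}\Big(\prod_x\cos a_x\Big).$$
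Since $\sup_x|a_x|=O(N^{-d/2})$ and $\sum_xa_x^2=O(1)$, it is enough to prove that, in probability,
$$\sum_xa_x^2\longrightarrow q\int G_1^2+\chi\int G_2^2+\chi\int G_3^2 .$$
The terms that involve a single replica converge by the mean ergodic theorem, and $E[m_0\hat\sigma_0]=0$. The remaining term is $2N^{-d}\sum_x(G_2G_3)(x/N)\hat\sigma_x\hat\sigma'_x$. For it we use
$$Q^{(2)}\big(\hat\sigma_x\hat\sigma_x'\hat\sigma_y\hat\sigma_y'\big)=\big\|E[\hat\sigma_0\hat\sigma_{y-x}\mid\mathcal F]\big\|^2\le4\big\|E[\hat\sigma_0\mid\mathcal F_{|y-x|}]\big\|^2 .$$
The right side vanishes as $|y-x|\to\infty$, by the backward martingale theorem. So this term tends to $0$ in $L^2$. $\square$

### 3.4. Proof of Proposition 3.2

In this proof constants may depend on $\varphi$. By the Schwarz inequality, the two sums in (3.2) are asymptotically bounded by $C\|F\|_{H^1}$. We may therefore assume that $F$ is supported in $\{X:|X|\le\ell\}$ for an integer $\ell$; from now on constants may depend on $F$ too. Let $u=u_N\in\mathcal U_N$ be any sequence. All sets $B$ below are odd.

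*Step 1: a multiplier.* We first assign a position $p(B)\in\mathbb Z^d$ to $B$. Let $t_1\le\dots\le t_k$ be the $i$-th coordinates of the points of $B$, listed with multiplicity, and set
$$p_i(B)=t_1-t_2+t_3-\dots+t_k .$$
As $k$ is odd, $p(B+x)=p(B)+x$. Inserting or deleting two equal entries does not change the alternating sum. Inserting two consecutive integers changes it by $\pm1$. Hence
$$p\big(B\triangle\{0,e_i\}\big)=p(B)+s_{i,B}\,e_i,\qquad s_{i,B}\in\{-1,1\}, \tag{3.7}$$
with $s_{i,\{0\}}=1$ and $s_{i,\{e_i\}}=-1$.

Let $\zeta:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,\ell+1]$ and to $0$ on $[\ell+2,\infty)$. Define
$$\Phi(B)=F\big(p(B)/N\big)\,\zeta\big(\rho(B)/N\big),\qquad a_{i,B}(x)=N\Big[\Phi\big((B\triangle\{0,e_i\})+x\big)-\Phi(B+x)\Big].$$
From (3.6) and (3.7) we get the following facts.

* (a) Uniformly in $B$ and $N$, the functions $x\mapsto\Phi(B+x)$ and $x\mapsto a_{i,B}(x)$ are bounded by $C$ and supported on at most $CN^d$ sites.
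* (b) $a_{i,B}(x)=0$ unless $\rho(B+x)\le(\ell+3)N$.
* (c) If $N\ge|p(B)|+\rho(B)$, then $\Phi(B+x)=F((p(B)+x)/N)$ for all $x$. So, for fixed $B$ and uniformly in $x$,
$$\Phi(B+x)=F(x/N)+O(1/N),\qquad a_{i,B}(x)=s_{i,B}\,\partial_iF(x/N)+O(1/N).$$

*Step 2: an exact identity.* Write $\varphi_b=\tau_x\varphi_i$ for $b=\{x,x+e_i\}$. Let $\varphi_{b,B}$ and $\varphi_{i,B}$ be the components of $\varphi_b$ and $\varphi_i$ in $\mathcal H_B$. The function $\tilde u=\sum_B\Phi(B)u_B$ is local, so (3.1) gives $\sum_b\langle\varphi_b,\nabla_b\tilde u\rangle=0$. By (3.5),
$$(\nabla_b\tilde u)_B=\Phi(B)(\nabla_bu)_B-\tfrac12\big[\Phi(B\triangle b)-\Phi(B)\big]\,\sigma_b\,\delta_bu_{B\triangle b}.$$
Since $\varphi_b$ vanishes on $\{\sigma_b=1\}$, we have $\sigma_b\varphi_{b,B}=-\varphi_{b,B\triangle b}$. We pair the last display with $\varphi_{b,B}$, sum over $b$ and $B$, and change $B$ into $B\triangle b$ in the second term. All sums are finite, and we obtain
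$$\sum_{b,B}\Phi(B)\langle\varphi_{b,B},(\nabla_bu)_B\rangle=\frac12\sum_{b,B}\big[\Phi(B\triangle b)-\Phi(B)\big]\langle\varphi_{b,B},\delta_bu_B\rangle .$$
After multiplication by $N^{1-d/2}$, this reads
$$N^{1-d/2}\sum_{i,B,x}\Phi(B+x)\big\langle\tau_x\varphi_{i,B},(\nabla_{x,i}u)_{B+x}\big\rangle=\frac12\sum_{i,B}S_{i,B}, \tag{3.8}$$
where
$$S_{i,B}=N^{-d/2}\sum_xa_{i,B}(x)\big\langle\tau_x\varphi_{i,B},\delta_{x,i}u_{B+x}\big\rangle .$$

*Step 3: the left side.* By the Schwarz inequality, the square of the difference between the left sides of (3.8) and (3.2) is at most
$$CN^2\mathcal E(u)\sum_{i,B}\|\varphi_{i,B}\|^2\;N^{-d}\sum_x\big(\Phi(B+x)-F(x/N)\big)^2 .$$
This tends to $0$ by (a), (c) and dominated convergence.

*Step 4: the right side.* Let $\mathcal B$ be a finite family of odd sets. By (a), (b) and the Schwarz inequality,
$$\Big(\sum_i\sum_{B\notin\mathcal B}|S_{i,B}|\Big)^2\le C\Big(\sum_i\sum_{B\notin\mathcal B}\|\varphi_{i,B}\|^2\Big)\Big(\sum_{B':\,\rho(B')\le(\ell+3)N}\ \sum_b\|\delta_bu_{B'}\|^2\Big).$$
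By Lemma 3.5, the last factor is bounded uniformly in $N$. The preceding factor is arbitrarily small when $\mathcal B$ is large. We may thus compute the asymptotics of $\sum_{i,B}S_{i,B}$ term by term.

Fix $i$ and $B$, and let $f=\delta_i^*\varphi_{i,B}$, the adjoint being taken in $L^2(Q)$. Then $f\in\mathcal H_B$. Also $E[f\mid\mathcal F]=0$, because $\delta_i$ annihilates $\mathcal F$-measurable functions. The functions $\tau_xf$ are mutually orthogonal, so (c) and Lemma 3.6 give
$$S_{i,B}=s_{i,B}\langle u,X_N(\partial_iF,f)\rangle+O(1/N)=s_{i,B}\,\alpha(f)\,\langle u,Z^N(\partial_iF)\rangle+o(1).$$
Finally,
$$\chi\,\alpha(f)=\sum_z\langle\varphi_{i,B},\delta_i\sigma_z\rangle=-2\langle\varphi_{i,B},\sigma_0+\sigma_{e_i}\rangle .$$
This equals $-2\langle\varphi_i,\sigma_0\rangle$ for $B=\{0\}$, equals $-2\langle\varphi_i,\sigma_{e_i}\rangle$ for $B=\{e_i\}$, and vanishes for all other $B$. With the signs given after (3.7), the right side of (3.8) equals that of (3.2). $\square$

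### 3.5. Proof of Proposition 3.3

Let $u\in\mathcal U_N$. By reversibility,
$$\langle N^2Lv_N,u\rangle=-\tfrac12N^2\sum_b\langle c_b\nabla_bv_N,\nabla_bu\rangle .$$
We insert (3.4) and replace $\xi^{j,\varepsilon}$ by $\xi^j$. Up to an error of at most $C_G\,\varepsilon+o(1)$, we get
$$-\frac12\sum_jN^{1-d/2}\sum_{x,i}\partial_jG(x/N)\langle\tau_x\varphi^j_i,\nabla_{x,i}u\rangle .$$
By Proposition 3.2 and (3.3), this equals
$$\chi^{-1}\sum_{i,j}\kappa_{ij}\langle u,Z^N(\partial_i\partial_jG)\rangle+o(1)=\langle u,Z^N(\mathcal AG)\rangle+o(1).$$
Let $h_N=(1-N^2L)^{-1}V_N$. Since local functions form a core, we have shown that
$$\|h_N\|_N=\sup_{u\in\mathcal U_N}\langle V_N,u\rangle\le C_G\,\varepsilon+o(1).$$

The Kipnis–Varadhan inequality, see [KLO, Lemma 2.4], states that for $h$ in the $L^2$ domain of $L$,
$$\mathbf E\Big[\sup_{t\le T}\Big(\int_0^tN^2Lh(\omega_s)\,ds\Big)^2\Big]\le24\,T\,N^2\mathcal E(h).$$
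As $V_N=h_N-N^2Lh_N$, the expectation in the proposition is at most $2T^2\|h_N\|^2+48\,TN^2\mathcal E(h_N)$. This proves the first assertion.

For the second assertion, constants may depend on $G$ and the $f_j$. Let $w_N'$ be the part of the sum defining $w_N$ that comes from $|x|\le N^2$. Then $w_N-w'_N\to0$ uniformly. For fixed $\omega$, the function $g\mapsto w'_N(g\omega)$ has mean zero, because the $f_j$ are odd. Changing $g_x$ changes its value by at most $CN^{-1-d/2}(1+|x|/N)^{-d}$. The Azuma–Hoeffding inequality and (Q2) give, for $\eta>0$,
$$Q(|w'_N|>\eta)\le2e^{-\eta^2N^2/C}.$$
The value of $w'_N$ changes only through exchanges across $O(N^{2d})$ bonds. By reversibility, the expected number of such exchanges in $[0,T]$ that land in $\{|w_N'|>\eta\}$ is at most $CTN^{2d+2}Q(|w'_N|>\eta)$. This tends to $0$. $\square$

## 4 Proof of Theorems 2.1 and 2.2

We begin with (2.5). Since $C^{-1}\le\chi\le1$, it suffices to bound $\kappa$. The upper bound follows from the choice $f=0$ in (2.2).

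For the lower bound, note that Lemma 3.4 extends to $v_N$ by approximation. Apply it with $y=y_N$, where $y_N/N\to a\ne0$. The contribution of $w_N$ to the left side vanishes as $N\to\infty$, and $E[(\sigma_x-\sigma_{x+y})^2]=2$. Using (3.4) on the right side, we obtain
$$2\int\big(G(X+a)-G(X)\big)^2dX\le C|a|^2\int\nabla G\cdot\kappa^\varepsilon\nabla G .$$
Let $\varepsilon\to0$, divide by $|a|^2$, and let $a\to0$ along each axis. This gives $\int|\nabla G|^2\le C\int\nabla G\cdot\kappa\nabla G$ for all $G\in\mathcal S$. By Plancherel's identity, $\kappa\ge C^{-1}\mathrm{Id}$.

Now start two replicas from $Q^{(2)}$ and let them evolve independently. Define
$$R^N_t(G)=Z^N_t(G)-Z^N_0(G)-\int_0^tZ^N_s(\mathcal AG)\,ds, \tag{4.1}$$
and let $Z'^N$, $R'^N$ be the corresponding fields of the second replica.

**Lemma 4.1.** *Tested against finitely many functions of $\mathcal S$, the family $(W^N,Z_0^N,Z_0'^N,R^N,R'^N)$ converges in law, the last two components in the Skorohod topology. The five limits are independent. The first three are those of Proposition 3.1, and the last two are continuous centered Gaussian processes with covariance (2.4).*

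**Proof.** Fix $\varepsilon>0$ and consider the martingale
$$M^N_t(G)=v_N(\omega_t)-v_N(\omega_0)-\int_0^tN^2Lv_N(\omega_s)\,ds .$$
By (3.4), its jumps are uniformly $O(N^{-1-d/2})$. Its predictable quadratic variation is $\int_0^tN^2\sum_bc_b(\nabla_bv_N)^2(\omega_s)\,ds$. By (3.4), stationarity and the mean ergodic theorem, this converges in $L^1$ to
$$2t\int\nabla G\cdot\kappa^\varepsilon\nabla G .$$
Mixed brackets follow by polarization, and martingales of different replicas are orthogonal. By the martingale central limit theorem [EK, Theorem 7.1.4], $(M^N,M'^N)$ converges to two independent Gaussian processes with covariance (2.4), with $\kappa^\varepsilon$ in place of $\kappa$.

Next, multiply the law of the process by a normalized continuous function of finitely many initial fields, bounded above and away from zero. The martingale property, the bound on the jumps and the convergence of the brackets are preserved, so the limit is the same. Together with Proposition 3.1, this gives joint convergence and independence from the initial fields.

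Finally,
$$R^N_t(G)-M^N_t(G)=\int_0^tV_N(\omega_s)\,ds-w_N(\omega_t)+w_N(\omega_0).$$
By Proposition 3.3, for every $\eta>0$,
$$\limsup_{N\to\infty}\mathbf P\Big(\sup_{t\le T}|R^N_t(G)-M^N_t(G)|>\eta\Big)\le4\,C_{G,T}\,\varepsilon^2\eta^{-2}.$$
The same holds for the second replica. Letting $\varepsilon\to0$ proves the lemma. $\square$

**Proof of Theorem 2.1.** By stationarity,
$$\mathbf E\Big[\Big(\int_s^tZ^N_{s'}(\mathcal AG)\,ds'\Big)^2\Big]\le C_G(t-s)^2 .$$
So the integral term of (4.1) is tight in $C([0,T])$. By Lemma 4.1, $Z^N(G)$ is tight with continuous limit points, for each $G\in\mathcal S$. By Mitoma's criterion [M], tightness of all these real processes implies tightness of $Z^N$ in $D([0,T],\mathcal S')$. The same applies to $Z'^N$ and to the constant process $W^N$.

Let $(W,Z,Z')$ be a limit point. By (4.1) and Lemma 4.1, both $Z$ and $Z'$ solve (2.3), and $W$, $(Z_0,R)$, $(Z_0',R')$ are independent with the prescribed laws. Since (2.3) determines the solution from its data, $(W^N,Z^N,Z'^N)$ converges to $W$ together with two copies of the Ornstein–Uhlenbeck process, all independent. $\square$

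**Proof of Theorem 2.2.** Subtracting a constant from $\Psi$, we may assume that the claimed limit is $0$. Let $\Psi_N$ and $\Psi_N'$ be the values of $\Psi$ on the two replicas. By the definition of $Q^{(2)}$,
$$E\Big[\big(\mathbf E[\Psi_N\mid\mathcal F]\big)^2\Big]=\mathbf E[\Psi_N\Psi'_N].$$
We have just shown that the two replicas converge to independent copies of $Z$. Hence the right side tends to $0$. $\square$

## 5 Appendix

We prove here the existence of equilibrium states and the moving particle lemma.

**Lemma 5.1.** *Let $\mathbb P$ be a translation invariant law under which the $J_A\in[-1,1]$ are independent and symmetric. On the torus of side $n$, draw independent couplings with these laws, and then spins from the Gibbs measure. Let $Q_n$ be the law of the periodic extension. Every limit point of $(Q_n)$ is a mixture of equilibrium states with coupling marginal $\mathbb P$.*

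**Proof.** Limit points exist because $\Omega$ is compact. A limit point $\bar Q$ is translation invariant and has coupling marginal $\mathbb P$. On the torus, the Hamiltonian, the partition function and the law of the couplings are gauge invariant. So (Q1) and (Q2), tested on a local function, hold for $Q_n$ when $n$ is large, and they pass to $\bar Q$.

Up to null sets, the translation invariant $\sigma$-field is generated by limits of spatial averages of local functions. These limits are unchanged by flips and by finitely supported gauge transformations. Therefore almost every ergodic component of $\bar Q$ satisfies (Q1) and is invariant under finitely supported gauge transformations; only countably many identities have to be checked. These transformations are dense in the gauge group, so (Q2) follows. Since $\mathbb P$ is ergodic, almost every component has coupling marginal $\mathbb P$. $\square$

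**Proof of Lemma 3.4.** The argument for product measures is that of [Q, Section 5]. Let $k\ge1$, and consider the weights $\pi(\sigma)=\exp\sum_{j=0}^k\lambda_j\sigma_j$ on $\{-1,1\}^{k+1}$, where $|\lambda_j|\le\lambda_*$ and $\lambda_*$ is an integer. Put
$$d_{ij}=\Big(\sum_\sigma\pi(\sigma)\big(\nabla_{ij}u(\sigma)\big)^2\Big)^{1/2}.$$
We claim that
$$d_{0k}\le C(\lambda_*)\sum_{j=1}^kd_{j-1,j}. \tag{5.1}$$

First suppose that $\lambda_i=\lambda_j=\lambda_l$. Fix the other spins and the sum $\sigma_i+\sigma_j+\sigma_l=\pm1$. Three configurations of equal weight remain, labelled by the position of the minority spin. Their contribution to $d_{ij}^2$ is $2\pi\,(u(i)-u(j))^2$, and similarly for the other two pairs. Minkowski's inequality gives
$$d_{il}\le d_{ij}+d_{jl}. \tag{5.2}$$

At the cost of a factor $C(\lambda_*)$ in the weights, we may assume that all $\lambda_j\in k^{-1}\mathbb Z$ and that $\lambda_0=\lambda_k=\lambda_*$. We prove the following statement by induction on $n$, for all fields with values in $k^{-1}\mathbb Z$: if $\lambda_i=\lambda_l=t$ and $\lambda_j\in[t-n/k,t]$ for $i<j<l$, then
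$$d_{il}\le e^{2n/k}\sum_{j=i+1}^ld_{j-1,j}.$$
For $n=0$ this follows from (5.2). For $n\ge1$, inequality (5.2) reduces it to the case where $\lambda_j<t$ for all $i<j<l$. We then lower $\lambda_i$ and $\lambda_l$ by $1/k$, apply the statement for $n-1$, and raise them again. Each of the two changes multiplies every $d$ by a factor between $e^{-1/k}$ and $e^{1/k}$. This completes the induction, and the case $n=2\lambda_*k$ gives (5.1).

We return to $Q$, and fix a shortest path from $0$ to $y$. By (Q1), nearest neighbour exchanges are uniformly bounded operators on $L^2(Q)$. The exchange of the endpoints $z,z'$ of a subpath of length at most $2r+1$ is a product of at most $4r+1$ exchanges along it. Hence
$$\|\nabla_{zz'}u\|^2\le C\sum_{b\ \in\ \rm subpath}\|\nabla_bu\|^2 . \tag{5.3}$$

If $|y|>2r+1$, cut the path into subpaths of lengths between $r+1$ and $2r+1$. Their endpoints are at mutual distances larger than $r$. Given $J$ and all other spins, the spins at these endpoints are therefore independent, with fields bounded by $C$. We apply (5.1) conditionally, use the Schwarz inequality, integrate, and apply (5.3). In all cases we obtain
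$$\|\nabla_{0y}u\|^2\le C|y|\sum_{b\ \in\ \rm path}\|\nabla_bu\|^2 .$$
Summing over all translates of the path proves the lemma. $\square$
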